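\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spt}{spt}

\title{Phase transitions and the Willmore conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marques and Neves proved that a closed surface of positive genus in $S^3$ has
Willmore energy at least $2\pi^2$, with equality only for conformal images of
the Clifford torus. We give a short proof of this theorem, in which the gradient
flow of the Allen--Cahn energy takes the place of Almgren--Pitts theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two classical curvature integrals of a closed surface in $\R^3$ are unchanged by
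conformal maps. The integral of the Gauss curvature records only the topology.
The integral of the squared mean curvature measures bending: it is at least
$4\pi$, and only round spheres attain this value. Willmore \cite{willmore}
predicted the corresponding bound for tori.

\subsection{Willmore Conjecture (1965)}
\textit{Every torus immersed in $\R^3$ satisfies $\int H^2\geq 2\pi^2$.}

\medskip

Stereographic projection moves the problem to the unit sphere $S^3\subset\R^4$.
From now on a \emph{surface} is smooth, closed, connected and embedded in $S^3$,
unless we say otherwise.

\subsection{Definition}
If $\Sigma$ has principal curvatures $k_1,k_2$ and $H=(k_1+k_2)/2$, its
\textbf{Willmore energy} is
\[
\W(\Sigma)=\int_\Sigma(1+H^2)\,d\Sigma .
\]
It is invariant under conformal transformations of $S^3$ \cite{white}. The
Clifford torus $S^1(1/\sqrt2)\times S^1(1/\sqrt2)$ is minimal and has energy
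$2\pi^2$.

Our purpose is to give a simpler proof of the following theorem of Marques and
Neves \cite{MN}.

\subsection*{Theorem A}
\textit{Every surface $\Sigma\subset S^3$ of genus $g\geq1$ has
$\W(\Sigma)\geq2\pi^2$. The surfaces attaining this value are exactly the
conformal images of the Clifford torus.}

\medskip

The conjecture follows, since an immersion that is not an embedding has energy at
least $8\pi$ (Li and Yau \cite{li-yau}).

Before \cite{MN}, the conjecture was known for certain conformal classes
\cite{li-yau,montiel-ros} and for antipodally symmetric tori (Ros \cite{ros}),
among other cases. The proof in \cite{MN} applies the Almgren--Pitts min-max
theory \cite{pitts} to a five-parameter family of surfaces. Rivi\`ere
\cite{riviere} later developed an approach by min-max for the area of Gauss maps.
Ni and Wang \cite{ni-wang} have recently treated tori in every codimension by
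Fourier analysis and estimates for curves. Their tools are more elementary than
ours, but their theorem does not cover genus $g\geq2$. The preprint
\cite{openai} finds the least volume of a non-equatorial minimal hypersurface of
$S^n$, again using Almgren--Pitts theory.

Guaraco \cite{guaraco} and Gaspar--Guaraco \cite{gaspar-guaraco} developed
min-max for the Allen--Cahn energy as an alternative to that theory, and Dey
\cite{dey} showed that the two theories have the same widths. On $S^3$, Hiesmayr
\cite{hiesmayr} studied the Allen--Cahn solutions of index five, and
Chen--Gaspar \cite{chen-gaspar} studied solutions of low energy with the results
of \cite{MN} as an input. Here we go in the opposite direction.

As in \cite{MN}, the minimal case comes first.

\subsection*{Theorem B}
\textit{A minimal surface $\Sigma\subset S^3$ of genus $g\geq1$ has area at least
$2\pi^2$. If its area is $2\pi^2$, it is congruent to the Clifford torus.}

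\medskip

Both theorems are deduced from the next one. The number $\A(\Sigma)$, introduced
in Definition \ref{def.A}, bounds the areas of the parallel surfaces of all
conformal images of $\Sigma$.

\subsection*{Theorem C}
\textit{There is a minimal surface $\Sigma_0\subset S^3$ of positive genus such
that
\[
\area(\Sigma_0)\leq\A(\Sigma)\leq\W(\Sigma)
\]
for every surface $\Sigma\subset S^3$ of positive genus.}

\section{Main ideas and organization}

The strategy is that of Marques and Neves. We take from them the canonical
family, the discovery that a boundary degree equals the genus, and the
perturbation argument that leads to Urbano's theorem. No result of \cite{MN} is
assumed. The simplification lies in how these ideas are connected.

\subsection{Canonical family}
Let $d_v$, $v\in B^4$, be the signed distance functions of the conformal images
of $\Sigma$. We work with the functions $\tanh((d_v-t)/\e)$ instead of the level
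sets $\{d_v=t\}$. This is the usual way of passing from surfaces to phase
transitions \cite{modica,guaraco}. These functions depend continuously on $(v,t)$
in a Hilbert space, and their Allen--Cahn energy is at most $\A(\Sigma)$. No
discretization, interpolation or control of mass concentration is needed.

\subsection{The boundary}
For fixed $\e$, the energy of these functions is continuous under uniform
convergence of $d_v$. Hence we need not extend the family to $|v|=1$, and can
stop at a radius close to one. There a first-order Taylor expansion shows that
$d_v$ is almost the signed distance to a round sphere. The center of that sphere
is given by an explicit map of degree $g$.

\subsection{Lower bound on width}
Because this degree is not zero, every deformation of the family that fixes its
boundary contains a function with zero mean and zero first moments. By the
isoperimetric inequality, such a function has energy above a fixed $\alpha>4\pi$.
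The gradient flow then gives a critical value between $\alpha$ and $\A(\Sigma)$.
The corresponding gap for sets of half volume and zero centroid appears in
\cite{openai}, where it is applied to a different family built from a minimal
hypersurface.

\subsection{Proofs of Theorems A and B}
We take the lowest critical value above $\alpha$ and let $\e\to0$. This produces
$\Sigma_0$, already with least area. A single application of Fatou's lemma
describes the members of the canonical family of almost maximal area. It yields
both the index bound for $\Sigma_0$ and the equality case of Theorem A.

\subsection{The technique}
Besides textbook material, the proof quotes the isoperimetric inequality on
$S^3$, Allard's theory of stationary varifolds, the theorems of Almgren and
Urbano on minimal surfaces in $S^3$, and the convergence theorem of Hutchinson
and Tonegawa. Each is stated where it is used. The last one is the only
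substantial input absent from \cite{MN}. It concerns arbitrary critical points of
bounded energy and does not assert smoothness of the limit, which we prove from
the bound $2\pi^2<8\pi$. We use no regularity theory for stable or almost
minimizing surfaces, and no index estimate for min-max critical points.

\subsection{Organization}
Part I contains the argument. Sections \ref{s.first} and \ref{s.boundary} treat
the canonical family, Sections \ref{s.AC}--\ref{s.width} prove Theorem C, and
Sections \ref{s.B} and \ref{s.A} prove Theorems B and A. Two proofs are deferred
to Part II: the description of almost maximal members (Section \ref{s.max}) and
the regularity of the limit (Section \ref{s.reg}).

\part*{Part I. Proof of the Willmore conjecture}

\section{Canonical family: First properties}\label{s.first}

\subsection{Notation and definitions}
Let $\Sigma$ be a surface of genus $g$, let $\Omega$ be a component of
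$S^3\setminus\Sigma$, and let $N$ be the unit normal pointing out of $\Omega$.
The principal curvatures $k_1,k_2$ are the eigenvalues of $dN$. For $v$ in the
open unit ball $B^4$, the map
\[
F_v(x)=\rho\,(x-v)-v,\qquad \rho=\frac{1-|v|^2}{|x-v|^2},
\]
is a conformal transformation of $S^3$ with length factor $\rho$. Put
$\Sigma_v=F_v(\Sigma)$, $\Omega_v=F_v(\Omega)$, and
\[
d_v=\dist(\cdot,\Omega_v)-\dist(\cdot,S^3\setminus\Omega_v).
\]
This is the signed distance to $\Sigma_v$, and $|\nabla d_v|=1$ almost
everywhere. The principal curvatures of $\Sigma_v$ at $F_v(x)$ are
$\kappa_i/\rho$, where
\begin{equation}\label{kappa}
\kappa_i=k_i+\partial_N\log\rho=k_i+\frac{2\langle v,N\rangle}{|x-v|^2}.
\end{equation}

\subsection{Definition}\label{def.A}
For $t\in[-\pi,\pi]$, with $c_+=\max\{c,0\}$, set
\[
a(\Sigma,t)=\int_\Sigma(\cos t+k_1\sin t)_+(\cos t+k_2\sin t)_+\,d\Sigma,
\qquad
\A(\Sigma)=\sup_{v,t}a(\Sigma_v,t).
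\]
For small $|t|$, $a(\Sigma,t)$ is the area of the parallel surface at signed
distance $t$. The following estimate is due to Ros \cite{ros}, after Heintze and
Karcher \cite{heintze-karcher}.

\subsection{Theorem}\label{t.area}
\textit{We have $\A(\Sigma)\leq\W(\Sigma)$. Moreover, for every $v\in B^4$ and
every continuous $\psi:\R\to[0,\infty)$,}
\begin{equation}\label{coarea}
\int_{S^3}\psi(d_v)\leq\A(\Sigma)\int_\R\psi(t)\,dt .
\end{equation}

\begin{proof}
Put $\eta=(\kappa_1+\kappa_2)/2$, $\delta=(k_1-k_2)/2$, and
\[
J=(\rho\cos t+\kappa_1\sin t)_+(\rho\cos t+\kappa_2\sin t)_+,
\qquad D=\rho^2+\eta^2-J.
\]
By conformal invariance and a change of variables,
\begin{equation}\label{deficit}
\W(\Sigma)-a(\Sigma_v,t)=\int_\Sigma D\,d\Sigma .
\end{equation}
Expanding the product gives
\begin{equation}\label{D}
D=(\rho\sin t-\eta\cos t)^2+\delta^2\sin^2t\qquad\text{wherever }J>0.
\end{equation}
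Thus $D\geq0$ everywhere, which proves the first claim.

For the second, let $N$ and $k_i$ refer to $\Sigma_v$. The map
$P(x,t)=\cos t\,x+\sin t\,N(x)$ on $\Sigma_v\times[-\pi,\pi]$ has Jacobian
$|(\cos t+k_1\sin t)(\cos t+k_2\sin t)|$. It sends
$Z=\{(x,t):d_v(P(x,t))=t\}$ onto $S^3$. If $(x,t)\in Z$, then $x$ is a nearest
point to $P(x,t)$, so the function $\langle P(x,t),\cdot\rangle$ on $\Sigma_v$
has a maximum at $x$. Its Hessian there has eigenvalues $-(\cos t+k_i\sin t)$.
Both factors of the Jacobian are therefore nonnegative on $Z$, and the area
formula gives $\int_{S^3}\psi(d_v)\leq\int_{-\pi}^\pi\psi(t)\,a(\Sigma_v,t)\,dt$.
\end{proof}

We also need to know when the estimate is almost sharp.

\subsection{Theorem}\label{t.max}
\textit{Let surfaces $\Sigma^n$ converge smoothly, as normal graphs, to a surface
$\Sigma$ of positive genus. Suppose $(v_n,t_n)\in B^4\times[-\pi,\pi]$ and
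\[
\W(\Sigma^n)-a(F_{v_n}(\Sigma^n),t_n)\to0 .
\]
Then a subsequence of $(v_n,t_n)$ converges to $(v,0)$, where $|v|<1$ and
$\Sigma_v$ is minimal.}

\medskip

This is proved in Section \ref{s.max}.

\section{Canonical family: Boundary behavior}\label{s.boundary}

\subsection{Extended Gauss map}
Choose a Morse function $f$ on $S^3$, with $0$ as a regular value, such that
$\Omega=\{f<0\}$ and $\Sigma=\{f=0\}$. For $0<r<1$ and $p\in S^3$ define
\[
\lambda=\frac{1-r}{1+r},\qquad
Y_r(p)=f(p)\,p+2\lambda\nabla f(p),\qquad G_r=\frac{Y_r}{|Y_r|}.
\]
Since $f$ and $\nabla f$ have no common zero, $|Y_r|\geq c\lambda$ for some $c>0$
independent of $r$.

The next computation is an instance of Khimshiashvili's formula for the degree of
a gradient \cite{khimshiashvili}.

\subsection{Theorem}\label{t.degree}
\textit{The degree of $G_r:S^3\to S^3$ is $g$.}

\begin{proof}
The maps $G_r$ are homotopic to one another, so assume $2\lambda=1$. Fix
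$S>\max|f|$ and consider the vector field
\[
X\big((1+s)p\big)=(f(p)+s)\,p+\nabla f(p),\qquad p\in S^3,\quad 0\leq s\leq S,
\]
on a spherical shell in $\R^4$. On the inner sphere it is $Y_r$. On the outer
sphere it points outward, so it has degree one. It vanishes exactly when $p$ is a
critical point of $f$ in $\Omega$ and $s=-f(p)$. At such a zero, $dX$ fixes $p$
and acts on $T_pS^3$ as a positive multiple of the Hessian of $f$. By Morse
theory,
\[
1-\deg G_r=\sum_{p\in\Omega,\ \nabla f(p)=0}(-1)^{\operatorname{index}(p)}
=\chi(\overline\Omega)=\tfrac12\chi(\Sigma)=1-g.\qedhere
\]
\end{proof}

For $e\in S^3$, let $\ell_e(y)=\arcsin\langle e,y\rangle$ be the signed distance
to the great sphere $e^\perp$.

\subsection{Theorem}\label{t.boundary}
\textit{Writing $e=G_r(p)$, we have}
\[
\theta(r):=\sup_{p\in S^3}\big\|d_{rp}-\ell_e-\ell_e(p)\big\|_{L^\infty(S^3)}
\longrightarrow0\qquad\text{as }r\to1.
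\]

\begin{proof}
In the stereographic coordinate
\[
z=\frac{y-\langle y,p\rangle p}{1+\langle y,p\rangle}\in T_pS^3,
\]
the map $F_{rp}$ is $z\mapsto z/\lambda$. Hence, uniformly for bounded $z$,
\[
f(F_{rp}^{-1}(y))=f(p)+2\lambda\langle\nabla f(p),z\rangle+O(\lambda^2).
\]
Since $|Y_r|\geq c\lambda$, this can be written as
\begin{equation}\label{taylor}
\frac{1+\langle y,p\rangle}{|Y_r(p)|}\,f(F_{rp}^{-1}(y))
=\langle G_r(p),p+y\rangle+O(\lambda).
\end{equation}

It suffices to consider sequences $r_n\to1$, $p_n\to p$ with $G_{r_n}(p_n)\to e$.
Put $\Omega_n=\Omega_{r_np_n}$ and $b=\ell_e+\ell_e(p)$. The function $b$ has the
sign of $\langle e,p+\cdot\rangle$, and it vanishes at $-p$. By \eqref{taylor},
each compact subset of $\{b<0\}$ eventually lies in $\Omega_n$, and each compact
subset of $\{b>0\}$ eventually lies in its complement. So $\overline\Omega_n$ and
$S^3\setminus\Omega_n$ converge in Hausdorff distance to the caps $\{b\leq0\}$
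and $\{b\geq0\}$. This holds also when a cap is a single point, because the sets
are nonempty. Consequently $d_{r_np_n}$ converges uniformly to
\[
\dist(\cdot,\{b\leq0\})-\dist(\cdot,\{b\geq0\})=b.\qedhere
\]
\end{proof}

\section{The Allen--Cahn energy}\label{s.AC}

\subsection{Definition}
For $\e>0$ and $u\in H^1(S^3)$, let
\[
E_\e(u)=\frac38\int_{S^3}\Big(\e|\nabla u|^2+\frac{(1-u^2)^2}{\e}\Big).
\]
The constant is chosen so that a transition from $-1$ to $1$ costs one unit per
unit area. Critical points solve $\e^2\Delta u+2u(1-u^2)=0$. They are smooth, and
they satisfy $|u|\leq1$ by the maximum principle.

\subsection{Lemma}\label{l.retract}
\textit{If $E_\e$ has no critical value in $[\alpha,\beta]$, there is a
continuous map $R:\{E_\e\leq\beta\}\to\{E_\e\leq\alpha\}$ that fixes every $u$
with $E_\e(u)\leq\alpha$.}

\begin{proof}
If $\beta<\alpha$, take the inclusion. Otherwise, note that $E_\e$ is smooth and
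has bounded sublevel sets. As $H^1\subset L^4$ is compact, $\nabla E_\e$ is a
positive multiple of the identity plus a compact map. So the Palais--Smale
condition holds, and $\|\nabla E_\e\|$ has a positive lower bound on
$\{\alpha\leq E_\e\leq\beta\}$. Let $R(u)$ be the result of flowing $u$ along
$-\nabla E_\e/\|\nabla E_\e\|^2$ for time $(E_\e(u)-\alpha)_+$.
\end{proof}

\subsection{Theorem}\label{t.limit}
\textit{Let $u_n$ be critical points of $E_{\e_n}$, with $\e_n\to0$ and
$E_{\e_n}(u_n)\to\omega\in(4\pi,8\pi)$. Then $S^3$ contains a minimal surface of
positive genus and area $\omega$.}

\medskip

This is proved in Section \ref{s.reg}.

\section{Min-max family}\label{s.family}

Fix $\e>0$ and a surface $\Sigma$ of genus $g$. For $v\in B^4$ and
$t\in[-\infty,\infty]$, put
\[
u_{v,t}=\tanh\frac{d_v-t}{\e}.
\]
As $t$ increases, the mean value of $u_{v,t}$ decreases strictly from $1$ to
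$-1$.

\subsection{Definition}
The \textbf{min-max family} $\Phi:B^4\times[-1,1]\to H^1(S^3)$ sends $(v,s)$ to
the function $u_{v,t}$ with mean value $s$. We test it with the continuous map
\[
\Psi:H^1(S^3)\to\R^4\times\R,\qquad
\Psi(u)=\Big(\int_{S^3}u(y)\,y\,dy,\ \frac1{2\pi^2}\int_{S^3}u\Big).
\]

\subsection{Theorem}\label{t.family}
\textit{The map $\Phi$ is continuous, and $E_\e\circ\Phi\leq\A(\Sigma)$. Given
$\alpha>4\pi$, there is $r<1$ such that $K=\{|v|\leq r\}\times[-1,1]$ satisfies:
\begin{itemize}
\item[(i)] $E_\e\circ\Phi\leq\alpha$ on $\partial K$;
\item[(ii)] $\Psi\circ\Phi$ maps $\partial K$ to $\R^5\setminus\{0\}$ with degree
$g$.
\end{itemize}}

\begin{proof}
The map $v\mapsto d_v$ is continuous in the uniform norm. Since $|\nabla d_v|=1$
almost everywhere, it is weakly continuous in $H^1$ with $\|\nabla d_v\|_{L^2}$
constant, and hence it is continuous in $H^1$. Thus $u_{v,t}$ is continuous in
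$(v,t)$, including at $t=\pm\infty$. By strict monotonicity, $t$ is a continuous
function of $(v,s)$. So $\Phi$ is continuous.

Using $|\nabla d_v|=1$ again,
\begin{equation}\label{energy}
E_\e(u_{v,t})=\int_{S^3}\psi(d_v-t),\qquad
\psi(\tau)=\frac3{4\e}\sech^4\frac\tau\e,\qquad\int_\R\psi=1.
\end{equation}
By \eqref{coarea}, this is at most $\A(\Sigma)$.

(i) The energy vanishes when $s=\pm1$. Suppose $v=rp$, and let $e=G_r(p)$. The
level sets of $\ell_e$ have area at most $4\pi$, so
$\int_{S^3}\psi(\ell_e+c)\leq4\pi$ for every constant $c$. Since $\psi$ is
Lipschitz, \eqref{energy} gives $E_\e(u_{v,t})\leq4\pi+C_\e\theta(r)$ for all $p$
and $t$. By Theorem \ref{t.boundary}, this is below $\alpha$ when $r$ is close to
one.

(ii) Write $\Psi(\Phi(v,s))=(m(v,s),s)$. The function $\tanh(\ell_e/\e)$ has mean
zero, and its first moment is $c_\e e$, with $c_\e>0$ independent of $e$. If
$v=rp$ and $u_{v,t}$ has mean zero, the monotonicity of $\tanh$ forces
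$|t-\ell_e(p)|\leq\theta(r)$, and so $|d_v-t-\ell_e|\leq2\theta(r)$. Therefore,
for $r$ close to one,
\[
|m(rp,0)-c_\e G_r(p)|<c_\e\qquad\text{for all }p\in S^3.
\]
By Theorem \ref{t.degree}, $m(\cdot,0)$ has no zero on $\{|v|=r\}$ and has degree
$g$ there. The homotopy $(m(v,\tau s),s)$, $0\leq\tau\leq1$, has no zero on
$\partial K$. It joins $\Psi\circ\Phi$ to the product map $(m(v,0),s)$, which has
degree $g$.
\end{proof}

\section{Lower bound on width}\label{s.width}

We use the isoperimetric inequality in the following form (see \cite{BDF}): a set
of half the volume of $S^3$ has perimeter at least $4\pi$, with equality only if
it is a hemisphere up to a null set. The next lemma combines the gap from
\cite{openai} with the Modica--Mortola compactness argument \cite{modica}.

\subsection{Lemma}\label{l.gap}
\textit{There are $\alpha>4\pi$ and $\e_0>0$ such that $E_\e(u)>\alpha$ whenever
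$\e<\e_0$ and $\Psi(u)=0$.}

\begin{proof}
Otherwise there are $\e_n\to0$ and $u_n$ with $\Psi(u_n)=0$ and
$\limsup E_{\e_n}(u_n)\leq4\pi$. Let $\bar u_n$ be the truncation of $u_n$ to
$[-1,1]$, and let $w_n=(3\bar u_n-\bar u_n^3)/4$. Then
\[
\int|\nabla w_n|=\frac34\int(1-\bar u_n^2)|\nabla\bar u_n|\leq E_{\e_n}(u_n),
\qquad\int(1-u_n^2)^2\to0 .
\]
By compactness in $BV$, a subsequence of $u_n$ converges in $L^1$ to a function
$u$ with values $\pm1$, and $w_n\to u/2$. By lower semicontinuity, $\{u=1\}$ has
perimeter at most $4\pi$. Since $\Psi(u)=0$, this set has half the volume, so it
is a hemisphere. But then the first moment of $u$ is not zero, a contradiction.
\end{proof}

Fix these constants $\alpha$ and $\e_0$.

\subsection{Theorem}\label{t.critical}
\textit{If $\Sigma$ has positive genus and $\e<\e_0$, then $E_\e$ has a critical
value in $[\alpha,\A(\Sigma)]$.}

\begin{proof}
Suppose not. Take $R$ from Lemma \ref{l.retract} with $\beta=\A(\Sigma)$, and $K$
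from Theorem \ref{t.family}. By Lemma \ref{l.gap}, $\Psi\circ R\circ\Phi$ has no
zero in $K$, so it has degree zero on $\partial K$. By Theorem
\ref{t.family}(i), it agrees with $\Psi\circ\Phi$ on $\partial K$. This
contradicts Theorem \ref{t.family}(ii).
\end{proof}

\subsection{Proof of Theorem C}
Let $\omega_\e$ be the infimum of the critical values of $E_\e$ in
$[\alpha,\infty)$, and let $\omega=\liminf_{\e\to0}\omega_\e$. By Theorems
\ref{t.critical} and \ref{t.area},
\[
4\pi<\alpha\leq\omega\leq\A(\Sigma)\leq\W(\Sigma)
\]
for every $\Sigma$ of positive genus. The Clifford torus shows that
$\omega\leq2\pi^2<8\pi$. Theorem \ref{t.limit} now gives a minimal surface
$\Sigma_0$ of positive genus and area $\omega$.\qed

\section{Proof of Theorem B}\label{s.B}

The second variation of area of a minimal surface $\Sigma\subset S^3$, with
second fundamental form $A$, is
\[
Q(\varphi)=-\int_\Sigma\varphi L\varphi,\qquad L=\Delta+|A|^2+2.
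\]
The index of $\Sigma$ is the largest dimension of a space on which $Q$ is
negative definite. Urbano's theorem \cite{urbano} says that a closed orientable
minimal surface in $S^3$ which is not totally geodesic has index at least five,
with equality only for the Clifford torus, up to isometry.

Keep the notation $\omega=\area(\Sigma_0)$.

\subsection{Theorem}\label{t.index}
\textit{A minimal surface $\Sigma$ of positive genus and area $\omega$ has index
at most five.}

\begin{proof}
We first note that
\begin{equation}\label{injective}
\langle v,N\rangle\equiv0\text{ on }\Sigma\quad\Longrightarrow\quad v=0.
\end{equation}
Indeed, if $v\neq0$, the function $\langle v,x\rangle$ on $\Sigma$ could be
critical only at $\pm v/|v|$, where its Hessian is $\mp|v|$ times the metric. It
would be a Morse function without saddles, which is impossible in positive genus.

Since $\Sigma$ is minimal, $L\langle v,N\rangle=2\langle v,N\rangle$. Hence
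\[
Q\big(t-2\langle v,N\rangle\big)
=-t^2\int_\Sigma|A|^2-2\int_\Sigma\big(t-2\langle v,N\rangle\big)^2 .
\]
By \eqref{injective} and $A\not\equiv0$, this is negative for all $(v,t)\neq0$ in
$\R^4\times\R$.

Suppose the index is at least six. Then there is a smooth $\varphi$ with
$Q(\varphi)<0$ that is $Q$-orthogonal to the five-dimensional space of functions
$t-2\langle v,N\rangle$. Let $\Sigma^s$ be the normal graph of $s\varphi$, and
set
\[
h(v,t,s)=a(F_v(\Sigma^s),t).
\]
Near the origin, $h$ is the area of a smooth family of surfaces. Since
$F_v(x)=x-2(v-\langle v,x\rangle x)+O(|v|^2)$, the normal velocity of this family
in the direction $(v,t,s)$ is $t-2\langle v,N\rangle+s\varphi$. So the origin is
a critical point of $h$, with negative definite Hessian
$Q(t-2\langle v,N\rangle)+s^2Q(\varphi)$. In particular, for some $c>0$,
\begin{equation}\label{local}
h(v,t,s)\leq\omega-cs^2\qquad\text{near the origin}.
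\end{equation}

On the other hand, Theorem C gives $\A(\Sigma^s)\geq\omega$. Take positive
$s_n\to0$ and choose $(v_n,t_n)$ with
\[
\omega-s_n^3\leq h(v_n,t_n,s_n)\leq\W(\Sigma^{s_n}).
\]
Both bounds tend to $\omega$. By Theorem \ref{t.max}, a subsequence of
$(v_n,t_n)$ tends to $(v,0)$ with $\Sigma_v$ minimal. As $\Sigma$ is minimal too,
\eqref{kappa} gives $\langle v,N\rangle\equiv0$, and so $v=0$. Now \eqref{local}
applies and gives $cs_n^2\leq s_n^3$, a contradiction.
\end{proof}

By Urbano's theorem, every minimal surface of positive genus and area $\omega$ is
congruent to the Clifford torus. Applied to $\Sigma_0$, this shows that
$\omega=2\pi^2$. Finally, any minimal surface $\Sigma$ of positive genus has
$\area(\Sigma)=\W(\Sigma)\geq\omega$ by Theorem C. This proves Theorem B.\qed

\section{Proof of Theorem A}\label{s.A}

If $\Sigma$ has positive genus, Theorems B and C give
\[
2\pi^2\leq\area(\Sigma_0)\leq\A(\Sigma)\leq\W(\Sigma).
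\]
Suppose $\W(\Sigma)=2\pi^2$. Then $\A(\Sigma)=\W(\Sigma)$, so Theorem
\ref{t.max}, with $\Sigma^n=\Sigma$, shows that some $\Sigma_v$ is minimal. Its
area is $\W(\Sigma_v)=2\pi^2$, and by Theorem B it is congruent to the Clifford
torus. Conversely, all conformal images of the Clifford torus have energy
$2\pi^2$.\qed

\part*{Part II. Technical work}

\section{Almost maximal members of the family}\label{s.max}

\subsection{Proof of Theorem \ref{t.max}}
Pass to a subsequence with $(v_n,t_n)\to(v,t)$, where $|v|\leq1$. The formulas
for $\rho,\kappa_i,\eta,J,D$ in Section \ref{s.first} make sense and are
continuous for $|v|\leq1$, provided $x\neq v$. Apply Fatou's lemma to
\eqref{deficit}, after pulling the integrals over $\Sigma^n$ back to $\Sigma$. We
find that $D=0$ on $\Sigma\setminus\{v\}$ for the limiting parameters. By
\eqref{D}, at every point where $(\rho,\eta)\neq(0,0)$ we have
\begin{equation}\label{equality}
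J>0,\qquad\rho\sin t=\eta\cos t,\qquad\delta\sin t=0 .
\end{equation}
Note that $\delta\not\equiv0$, because $\Sigma$ is not a round sphere.

If $|v|<1$, then $\rho>0$ and \eqref{equality} holds everywhere. The last
condition gives $\sin t=0$, the first gives $t=0$, and the second gives
$\eta\equiv0$. So $\Sigma_v$ is minimal, as required.

It remains to exclude $|v|=1$. In this case $\rho=0$, so \eqref{equality} shows
that $\delta=0$ wherever $\eta\neq0$. The inversion
\[
I(x)=\frac{x-v}{|x-v|^2}
\]
maps $S^3\setminus\{v\}$ conformally onto a hyperplane orthogonal to $v$. As in
\eqref{kappa}, the connected noncompact or closed surface
$\Sigma'=I(\Sigma\setminus\{v\})$ has principal curvatures $|x-v|^2\kappa_i$. It
is thus totally umbilic on the open set where its mean curvature is nonzero. The
mean curvature is then constant on each component of that set, so each component
is closed in $\Sigma'$. Since $\delta\not\equiv0$, the set must be empty.

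Hence $\Sigma'$ is minimal, and the coordinates of $I$ are harmonic on
$\Sigma\setminus\{v\}$. If $v\notin\Sigma$, they are constant, which is absurd.
If $v\in\Sigma$, then $\langle x-v,N(v)\rangle=O(|x-v|^2)$ on $\Sigma$. So the
harmonic function $\langle I,N(v)\rangle$ is bounded, extends across $v$, and is
constant. Then $\Sigma'$ lies in a plane, contradicting $\delta\not\equiv0$.\qed

\section{Regularity below \texorpdfstring{$8\pi$}{8 pi}}\label{s.reg}

We quote the following result from \cite[Theorem 1]{HT}. See
\cite[Appendix B]{guaraco} for the passage from Euclidean domains to closed
manifolds.

\subsection{Theorem (Hutchinson--Tonegawa)}\label{t.HT}
\textit{Let $u_n$ be critical points of $E_{\e_n}$ with $|u_n|\leq1$, $\e_n\to0$
and $E_{\e_n}(u_n)\to\omega<\infty$. After passing to a subsequence, $u_n$
converges in $L^1$ to some $u\in BV(S^3;\{\pm1\})$, and the energy measures
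converge to $\|V\|$, where $V$ is a stationary integral $2$-varifold of mass
$\omega$. The function $u$ is locally constant outside $\spt\|V\|$. The
multiplicity of $V$ is odd almost everywhere on the reduced boundary of
$\{u=1\}$, and even almost everywhere on the rest of $\spt\|V\|$.}

\medskip

We also use the monotonicity formula and tangent cones of stationary integral
varifolds, and Allard's regularity theorem \cite{allard,simon} in two forms. Near
a point of density one, such a varifold is a smooth minimal surface of
multiplicity one. If a sequence of them converges to a smooth surface of
multiplicity one, the convergence is locally smooth. The exclusion of triple
junctions below is a variant of an argument in \cite[Appendix A]{MN}.

\subsection{Proof of Theorem \ref{t.limit}}
Let $V$ and $u$ be given by Theorem \ref{t.HT}, and let $p\in\spt\|V\|$. The cone
over $V$ is stationary in $\R^4$. It has density $\Theta(V,p)$ at $p$ and density
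$\omega/4\pi$ at infinity. By monotonicity,
\begin{equation}\label{density}
\Theta(V,p)\leq\frac{\omega}{4\pi}<2 .
\end{equation}
So $V$ has multiplicity one almost everywhere. By the parity statement, $u$
changes sign across every smooth piece of $\spt\|V\|$.

Let $C\subset\R^3$ be a tangent cone to $V$ at $p$, and let $C'$ be a tangent
cone to $C$ at a point $q\neq0$ of its support. The cone $C'$ is invariant under
translations in the direction of $q$. It therefore consists of $k$ half-planes
with a common edge, counted with multiplicity, and
\[
k=2\Theta(C,q)\leq2\Theta(C,0)<4 .
\]
By stationarity, $C'$ is either a plane of multiplicity one or three distinct
half-planes of multiplicity one.

Suppose the latter, and take a circle that winds once around the edge and meets
each half-plane once, transversally. By a diagonal argument, $C'$ is a limit of
rescalings of $V$. Their supports converge locally in Hausdorff distance, by
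monotonicity, and they converge smoothly away from the edge, by Allard's theorem.
This gives a closed curve in $S^3$ that meets $\spt\|V\|$ in exactly three
points, transversally and at smooth points. The function $u$ would change sign
exactly three times along this curve, which is impossible.

Hence $C$ is smooth with multiplicity one away from the origin. Its link is a
union of disjoint great circles of $S^2$, and so is a single great circle. Thus
$\Theta(V,p)=1$ for every $p\in\spt\|V\|$. By Allard's theorem, $V$ is a smooth
embedded minimal surface of multiplicity one and area $\omega$, possibly
disconnected.

The first inequality in \eqref{density}, applied to a single component, shows
that each component has area at least $4\pi$. As $\omega<8\pi$, the surface is
connected. By Almgren's theorem \cite{almgren}, every minimal sphere in $S^3$ is
a great sphere and so has area $4\pi$. Since $\omega>4\pi$, the genus is
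positive.\qed

\end{document}
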